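\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\tV}{\tilde V}
\newcommand{\tw}{\mathbin{\tilde\times}}
\newcommand{\Xo}{X^\circ}

\title{\bf Collapsing three-manifolds\\ under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe three-manifolds with Ricci curvature bounded below, making no assumption on volume. In the complete oriented case, every ball of a small universal radius lies in one of six standard pieces, unless the whole manifold is small. We determine how such manifolds collapse, which extends the Shioya--Yamaguchi classification from sectional to Ricci curvature. In particular, a manifold close to a closed surface is Seifert fibred over it. The analytic input is that, during collapse to a two-dimensional space, the Ricci flow estimates of Simon and Topping survive precisely at the points where the limit is locally a plane.
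\end{abstract}

\tableofcontents

\section{Statement of the main results}

A unit ball in a three-manifold with a lower Ricci bound is well understood so long as its volume is not small. Simon and Topping \cite{ST1,ST2}, using also ideas of Hochard, showed that such a ball can be smoothed by Ricci flow for a definite time, with curvature at most $c_0/t$ and with the Ricci curvature still bounded below. It follows that a concentric ball of definite size lies inside a topological ball. All the constants degenerate as the volume tends to zero.

When it is the \emph{sectional} curvature that is bounded below, the case of small volume was settled by Shioya and Yamaguchi \cite{ShY}. Their work rests on Alexandrov geometry and on Yamaguchi's fibration theorem \cite{Ya}. Neither is available under a Ricci bound, and from dimension four onwards the fibration theorem is actually false, by an example of Anderson \cite{An}.

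In this paper we remove the volume hypothesis in dimension three. We write $I=[0,1]$, and $\RP^2\tw I$ and $K^2\tw I$ for the orientable twisted $I$-bundles over the projective plane and the Klein bottle.

\begin{thm}[Main theorem]\label{main}
For each $\lambda>1$ there exists $\ep>0$ such that the following is true. Suppose that $(M^3,g)$ is complete and oriented, with $\Ric_g\geq -2$, and that $x_0\in M$. Then at least one of the following holds.
\begin{enumerate}
\item $M$ is closed, has diameter less than $1$, and is diffeomorphic to $S^1\times S^2$, to $\RP^3\#\RP^3$, or to a spherical, flat or Nil manifold.
\item There exist $r\in[\ep,1]$ and compact submanifolds $N$ and $N'$ with
$$B(x_0,\ep)\subset N\subset B(x_0,r)\subset B(x_0,\lambda r)\subset N'\subset B(x_0,1),$$
such that $N'$ is obtained from $N$ by adding a collar, and $N$ is diffeomorphic to one of
$$D^3,\quad S^1\times D^2,\quad S^2\times I,\quad T^2\times I,\quad \RP^2\tw I,\quad K^2\tw I.$$
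\end{enumerate}
\end{thm}

The six pieces are the disc bundles over the souls of open oriented three-manifolds of nonnegative sectional curvature. Theorem \ref{main} can thus be viewed as a local, quantitative counterpart of the theorems of Schoen--Yau \cite{SY} and Liu \cite{Liu} on nonnegative Ricci curvature.

The same analysis tells us how the pieces fit together. By a \emph{core} of the interior of a compact surface we mean the complement of an open collar of the boundary.

\begin{thm}[Classification of collapse]\label{collapse}
Suppose that $(M_i^3,g_i)$ are closed and oriented, with $\Ric_{g_i}\geq-2$ and volume tending to zero, and that they converge to a compact metric space $X$ in the Gromov--Hausdorff sense. Then after passing to a subsequence, one of the following holds for large $i$.
\begin{enumerate}
\item $X$ is a point, and $M_i$ is as in the first case of Theorem \ref{main}.
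\item $X$ is a circle, and $M_i$ is an $S^2$-bundle or a $T^2$-bundle over $X$.
\item $X$ is an interval, and $M_i$ is a union of two caps along their boundaries. Either each cap is $D^3$ or $\RP^2\tw I$, or each cap is $S^1\times D^2$ or $K^2\tw I$.
\item The points of $X$ that have a neighbourhood homeomorphic to $\R^2$ form a dense open set $\Xo$, which is homeomorphic to the interior of a compact connected surface. For a suitable core $K\subset\Xo$, which may be taken to contain any given compact subset of $\Xo$, we have
$$M_i=K_i\cup V_i^1\cup\dots\cup V_i^m.$$
Here $K_i$ is Seifert fibred over $K$, and each $V_i^a$ is a solid torus, attached over one of the $m\geq0$ boundary circles of $K$ so that its meridian is a fibre.
\end{enumerate}
The projections in cases 2 and 4 move points by a distance that tends to zero.
\end{thm}

The Seifert fibration comes from Ricci flow, run on manifolds of arbitrarily small volume. We can say exactly where this is possible. The dimension of a limit is defined in Section \ref{ingred}.

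\begin{thm}[Ricci flow during collapse]\label{flowthm}
Suppose that $(M_i^3,g_i,p_i)$ are complete and oriented, with $\Ric_{g_i}\geq-2$, and converge to a pointed space $X$ of dimension two. After passing to a subsequence, the following are equivalent for all $x\in X$ and $x_i\to x$.
\begin{enumerate}
\item[(a)] The point $x$ has a neighbourhood homeomorphic to $\R^2$.
\item[(b)] For some $r,v>0$ and all large $i$, the $r$-ball about a lift of $x_i$ in the universal cover of $B(x_i,r)$ has volume at least $v$.
\item[(c)] For some $r,T,c_0,\alpha>0$ and all large $i$, there is a Ricci flow $g_i(t)$ on $B(x_i,r)$, for $t\in[0,T]$, with $g_i(0)=g_i$ and
\begin{equation}\label{flowest}
|\Rm|_{g_i(t)}\leq c_0/t,\qquad \Ric_{g_i(t)}\geq-\alpha .
\end{equation}
\end{enumerate}
\end{thm}

\begin{cor}\label{closedcor}
Let $X$ be a metric space homeomorphic to a closed surface, and let $\eta>0$. Then there exist $\ep,T,c_0,\alpha>0$ such that every closed oriented $(M^3,g)$ with $\Ric_g\geq-2$ and $d_{GH}(M,X)<\ep$ has the following properties. There is a Seifert fibration $M\to X$ that is an $\eta$-Gromov--Hausdorff approximation. The Ricci flow starting at $g$ exists on $[0,T]$ and satisfies \eqref{flowest}.
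\end{cor}

\begin{rmk}
Condition (a) can fail. The product of a circle with a long thin convex two-sphere collapses to an annulus. Its Ricci flow becomes extinct in a time proportional to the area of the sphere.
\end{rmk}

\begin{rmk}
The fact that a sufficiently collapsed closed three-manifold is a graph manifold already follows from Gromov's work on simplicial volume \cite{Gr} together with geometrisation; see also \cite{BBBMP}. That argument does not relate the decomposition to the limit space, and it gives no local models. We too use geometrisation, through (Q5) below.

The topology of two-dimensional limits themselves, for any dimension of the approximating manifolds, is the subject of recent work of Bru\`e and Deng \cite{BD}. We do not use their results. Our concern is the manifolds, and we say nothing about the topology of $X\setminus \Xo$ beyond what the proofs require.
\end{rmk}

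\begin{rmk}
Ricci flow smoothing under the \emph{hypothesis} that local covers are noncollapsed has been studied by Huang--Kong--Rong--Xu \cite{HKRX} and Huang--Wang \cite{HW}. The new point in Theorem \ref{flowthm} is that in dimension three this hypothesis is a consequence of the topology of the limit. Our use of equivariant limits of covers follows Kapovitch--Wilking \cite{KW} and Pan \cite{Pan}.
\end{rmk}

Throughout, we do not distinguish between the smooth and topological categories, which agree in dimensions two and three.

\section{Ingredients in the proof of the main theorem \ref{main}}\label{ingred}

From now on, $(M_i,g_i,p_i)$ are complete connected oriented three-manifolds with $\Ric\geq-2$, converging to $(X,p)$. We place all these spaces in a single metric space. Given $x\in X$, the symbol $x_i$ denotes points of $M_i$ converging to $x$. For subsets $A_i\subset M_i$, we write $A_i\to x$ if $\sup_{a\in A_i}d(a,x)\to0$.

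We pass to subsequences freely, and we use two elementary facts without comment. First, to prove that some property holds throughout $B(x_i,r)$ for some $r>0$ and all large $i$, it is enough to rule out a subsequence of counterexamples converging to $x$. Second, a loop in $B(y,\rho)$ is homotopic in that ball to a product of loops at $y$ of length less than $3\rho$.

Let $\tV(y,r)$ be the volume of the $r$-ball about a lift of $y$ in the universal cover of $B(y,r)$. This is at least the volume of the $r$-ball about a lift of $y$ in any cover of any larger open set. Hence Bishop--Gromov gives a universal $c>0$ such that
\begin{equation}\label{BG}
\tV(z,s)\geq c\,(s/r)^3\,\tV(y,r)\qquad\text{if } r\leq100,\ \ d(y,z)\leq r/4,\ \ s\leq r/2 .
\end{equation}

There are three main supporting results. The first is where the dimension really matters.

\begin{lemma}[Planar balls unwrap]\label{planar}
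There exist $\de_1,v_1>0$ with the following property. Suppose that $(M^3,g)$ is complete and oriented, with $\Ric\geq-\de_1$, and that $B(q,100)$ is within pointed Gromov--Hausdorff distance $\de_1$ of the disc of radius $100$ in $\R^2$. Then $\tV(q,1)\geq v_1$.
\end{lemma}

The second is the local existence theorem of \cite{ST2}, with volume measured upstairs. For an open set $\Omega$, write $\Omega_d=\{y: B(y,d)\subset\subset\Omega\}$.

\begin{lemma}[Local flows]\label{localflow}
Given $v>0$ and $r\in(0,1]$, there exist $T,c_0,\alpha>0$ with the following property. Suppose that $(M^3,g_0)$ is complete, with $\Ric\geq-2$, that $\Omega\subset\subset M$ is open, and that $\tV(y,r)\geq v$ for all $y\in\Omega$. Then there is a Ricci flow on $\Omega_r$, for $t\in[0,T]$, starting at $g_0$ and satisfying \eqref{flowest}.
\end{lemma}

The third prevents topology from hiding at a point. Suppose that $A_i\to x$ are closed sets, that $\pi_i:\hat U_i\to U_i$ is a covering of a connected open set containing $B(x_i,4r)$, and that $\hat x_i$ is a lift of $x_i$. An \emph{arm} is a lift of a minimising geodesic of length $r$ issuing from $x_i$, with initial point at distance $o(1)$ from $\hat x_i$. Two arms are \emph{separated} if their final points lie in different components of $\pi_i^{-1}(U_i\setminus A_i)$.

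\begin{lemma}[The branching lemma]\label{branch}
\leavevmode
\begin{enumerate}
\item[(a)] There cannot be three pairwise separated arms for every $i$.
\item[(b)] If there are two separated arms for every $i$, and either $U_i=M_i$ or $\pi_i$ is the identity, then $X$ has dimension one.
\end{enumerate}
\end{lemma}

These combine as follows when $X$ has dimension two. By Lemma \ref{planar}, local covers are noncollapsed near every regular point. Wherever that is so, Lemma \ref{localflow} lets us smooth the metric, and the theory of collapse with bounded curvature produces a Seifert fibration. At the remaining points, Lemma \ref{branch} forces all small loops to be contractible. The fibres die there, and this lets us enclose each such point in a two-sphere. One-dimensional limits are handled by Lemma \ref{branch} and three-manifold topology.

We end this section by stating the results that we quote.

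\medskip\noindent\textbf{(Q1) Splitting} \cite{CC1,CC2,Co}. Let $Y$ be a pointed limit of three-dimensional balls $B(q_j,R_j)$, each compactly contained in its manifold, with $\Ric\geq-\de_j$, where $R_j\to\infty$ and $\de_j\to0$. Then each line in $Y$ splits off isometrically, and $Y$ has Hausdorff dimension at most three. If $Y=\R^3$, then $\Vol B(q_j,1)\to4\pi/3$.

\medskip\noindent\textbf{(Q2) Limit spaces.} There is a unique $k\in\{0,1,2,3\}$, which we call the \emph{dimension} of $X$, such that all tangent cones at almost every point are $\R^k$. We call these points \emph{regular}. Almost every pair of points is joined by a minimising geodesic consisting of regular points \cite{CN}. Here the limit measure has full support. Minimising geodesics in $X$ do not branch \cite{De}. We have $k=3$ if and only if the sequence is noncollapsed \cite{CC2}. If $k=1$, then $X$ is a one-manifold, possibly with boundary \cite{KL}.

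\medskip\noindent\textbf{(Q3) The Margulis lemma} \cite{KW}. There is a universal $\ep_0>0$ such that for $y\in M_i$ and $r\leq1$, the image of $\pi_1(B(y,\ep_0r))$ in $\pi_1(B(y,r))$ is virtually nilpotent.

\medskip\noindent\textbf{(Q4) Collapse with bounded curvature} \cite{Fu1,Fu2,CFG}. Suppose that complete oriented three-manifolds $N_i$ with uniformly bounded curvature converge to a pointed Alexandrov space $Z$ of dimension two. Then $Z$ is a surface without boundary, carrying an orbifold structure with a discrete set of cone points. Let $K\subset Z$ be a compact subsurface whose boundary misses the cone points. After passing to a subsequence, there are compact submanifolds $K_i\subset N_i$ and Seifert fibrations $K_i\to K$ that move points by $o(1)$, with exceptional fibres over the cone points. (Reflector points do not occur, because the total space would then contain a fibred solid Klein bottle \cite[\S3]{Sc}.)

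\medskip\noindent\textbf{(Q5) Three-manifolds} \cite{AFW,He}. We use Dehn's lemma, the loop theorem, and the following facts about connected orientable three-manifolds $W$.
\begin{itemize}
\item If a proper subgroup of $\pi_2(W)$ is invariant under $\pi_1(W)$, then some embedded sphere lies outside it (the sphere theorem).
\item If $\pi_1(W)$ has torsion, then $W$ contains a punctured closed manifold with finite nontrivial fundamental group (Epstein).
\item If $W$ is compact, then a class in $H_2(W)$ with zero Gromov norm is represented by disjoint embedded spheres and tori \cite[Corollary 6.18]{Ga}.
\item If $W$ is compact and $\pi_1(W)$ is virtually nilpotent, then Perelman's geometrisation theorem has the following consequences. If $W$ is closed, it is one of the manifolds in the first case of Theorem \ref{main}; it is $S^3$ if $\pi_1=1$, and $\RP^3$ if $\pi_1=\Z_2$. If $\partial W$ is a nonempty union of tori, then $W$ is $S^1\times D^2$, $T^2\times I$ or $K^2\tw I$.
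\end{itemize}

\noindent\textbf{(Q6) Ricci flow.} Let $g(t)$ be a smooth three-dimensional Ricci flow, not necessarily complete.
\begin{enumerate}
\item[(i)] \cite[Lemma 4.1]{ST2} Suppose that $B_{g(t)}(y,1)$ is relatively compact, with $\Ric\geq-1$ there, for all $t$, and that $\Vol B_{g(0)}(y,1)\geq v_0$. Then $|\Rm|(y,t)\leq C_0/t$ for $t\leq\hat T$, where $C_0\geq1$ and $\hat T>0$ depend only on $v_0$.
\item[(ii)] \cite[Lemma 4.2]{ST2} Suppose that $B_{g(0)}(y,2)$ is relatively compact, and that on it $|\Rm|\leq c_0/t$, with $c_0\geq1$, and $\Ric_{g(0)}\geq-\de_0$. Then $\Ric_{g(t)}(y)\geq-100c_0\de_0$ for $t\leq\hat S(c_0,\de_0)$.
\item[(iii)] \cite[Lemmas 2.2 and 3.1]{ST2} If $|\Rm|\leq c_0/t$ on a relatively compact ball $B_{g(0)}(y,r)$, then this ball contains $B_{g(t)}(y,r-\beta\sqrt{c_0t})$, with $\beta$ universal. If also $\Ric\geq-\alpha$, then on a smaller ball and for a short time, both controlled, we have
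$$\gamma\, d_{g(0)}^{\,1+4c_0}\leq d_{g(t)}\leq e^{\alpha t}d_{g(0)},$$
with $\gamma>0$ controlled.
\item[(iv)] (Hochard \cite[Corollaire IV.1.2]{Ho}, and Shi \cite{Shi}.) There are universal $\Lambda\geq1\geq a>0$ with the following property. Suppose that $(N,h)$ has $|\Rm|\leq\rho^{-2}$. Then $h$ can be modified, away from the points whose $\rho$-balls are relatively compact, to a complete metric whose Ricci flow exists on $[0,a\rho^2]$ with $|\Rm|\leq\Lambda\rho^{-2}$. No bound on the injectivity radius is needed.
\end{enumerate}

\section{Branching and small spheres -- proof of Lemma \ref{branch}}

\begin{proof}[Proof of Lemma \ref{branch}]
Take points at parameters $s,s'>0$ on two separated arms. Any path between them projects to a path meeting $A_i$, so it has length at least $s+s'-o(1)$. In the limit, the two arms therefore form a minimising geodesic.

For (a), rescale by factors tending to infinity so slowly that the errors $o(1)$ still tend to zero. We obtain a space as in (Q1), with three rays from one point, any two of which form a line. The first two split off a factor $\R$. Along the third ray, the $\R$-coordinate must then both increase and decrease at unit rate, which is absurd.

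For (b), the arms converge in a limit of complete manifolds, to which (Q2) applies. Given $y\in B(x,r)\setminus\{x\}$, lift a minimising geodesic from $x_i$ to $y_i$ so that it starts at $\hat x_i$. It is separated from at least one of the two arms, so in the limit it continues that arm as a minimising geodesic. Since geodesics do not branch, it runs along the other arm. Thus $B(x,r)$ is a union of two segments.
\end{proof}

We shall produce separated arms in the following way.

\begin{rmk}\label{arms}
Let $\sigma_i$ be a minimising geodesic of length $r$ from $x_i$. Let $\phi_i$ be a homomorphism on $\pi_1(U_i,x_i)$ that kills every loop in the component of $U_i\setminus A_i$ containing the end of $\sigma_i$. Suppose that $m$ loops at $x_i$ of length $o(1)$ have distinct images under $\phi_i$. Then in the cover corresponding to $\ker\phi_i$, the $m$ associated lifts of $\sigma_i$ are pairwise separated arms.
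\end{rmk}

\begin{cor}\label{dual}
Suppose that $k\geq1$. If $F_i\to x$ are closed oriented surfaces and $c_i\to x$ are loops, then $F_i\cdot c_i=0$ for large $i$.
\end{cor}

\begin{proof}
Otherwise some loop $\gamma_i$ at $x_i$ of length $o(1)$ has nonzero intersection with $F_i$. Take $U_i=M_i$ and $A_i=F_i$, and let $\phi_i$ be the intersection number with $F_i$. Remark \ref{arms}, applied to $1,\gamma_i,\gamma_i^2$, gives three separated arms.
\end{proof}

\begin{lemma}[Small spheres bound balls]\label{spheres}
Suppose that $k=2$, $x\in X$ and $R>0$. Then there exists $r>0$ such that for large $i$, every embedded sphere in $B(x_i,r)$ bounds a ball in $B(x_i,R)$. In particular, for all sufficiently small $r$, the group $\pi_1(B(x_i,r))$ is torsion-free for large $i$.
\end{lemma}

\begin{proof}
Suppose that $S_i\to x$ are spheres that bound no such ball. Fix a small $\rho>0$. By Lemma \ref{branch}(b), with $\pi_i$ the identity, for large $i$ all points at distance $\rho$ from $x_i$ lie in one component $O_i$ of $B(x_i,4\rho)\setminus S_i$. This remains true if we let $\rho=\rho_i$ tend to zero slowly.

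If $S_i$ does not separate $M_i$, take a loop crossing it once. Replace the portion of the loop between its first exit from $B(x_i,\rho_i)$ and its last return by a path in $O_i$. The resulting loops contradict Corollary \ref{dual}.

So $S_i$ separates $M_i$, and the side $Q_i$ not containing $O_i$ lies in $B(x_i,\rho_i)$. It is not a ball, so $\pi_1(Q_i)\neq1$. Now $\pi_1(Q_i)$ is a free factor of $\pi_1(M_i)$. The projection $\phi_i$ onto it kills all loops outside $Q_i$, but does not kill some loop at $x_i$ of length $o(1)$. Remark \ref{arms} gives two separated arms, contradicting Lemma \ref{branch}(b).

For the last statement, take $R$ so small that $X\not\subset B(x,2R)$. Torsion would give a punctured closed manifold in $B(x_i,r)$ that is not simply connected. Its boundary sphere would bound a ball in $B(x_i,R)$, necessarily on the other side. This would force $M_i\subset B(x_i,R)$.
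\end{proof}

\section{Unwrapping -- proof of Lemma \ref{planar}}

We first show that over a plane, a single short loop of infinite order is enough to undo the collapse.

\begin{lemma}[The unwrapping lemma]\label{unwrap}
There exists $\de>0$ with the following property. Suppose that $N^3$ is connected, that $B(q,1/\de)\subset\subset N$, and that $\Ric\geq-\de$. Suppose that this ball is within pointed distance $\de$ of the disc of the same radius in $\R^2$. If some loop at $q$ of length at most $1$ has infinite order in $\pi_1(N)$, then $\Vol B(\tilde q,1)\geq1$ in the universal cover of $N$.
\end{lemma}

\begin{proof}
Take counterexamples with $\de\to0$, and pass to an equivariant limit $(Y,G)$ of the universal covers and their deck groups. Then $Y/G=\R^2$. Lines in $\R^2$ lift to lines in $Y$, so (Q1) gives $Y=\R^2\times Z$, where the orbits of $G$ are the slices $\{w\}\times Z$.

The powers of our loop move $\tilde q$ out of every compact set, in steps of length at most $1$. Hence $Z$ is unbounded. Being homogeneous, it contains a line. By (Q1) again, $Y=\R^3$ and $\Vol B(\tilde q,1)\to4\pi/3>1$, a contradiction.
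\end{proof}

The loop that we need is supplied by a linking argument. It works because the fibre of a map from a three-manifold to the plane, and a curve that links that fibre, are \emph{both} one-dimensional.

\begin{proof}[Proof of Lemma \ref{planar}]
Below, $C$ denotes universal constants. Using a partition of unity, construct a smooth map $u:B(q,99)\to\R^2$ that is a $C\de_1$-approximation, with $u(q)$ near $0$. Choose a regular value $w$ within $\de_1$ of $0$, and a ray from $w$ that is transverse to $u$. The preimage $F$ of $w$ is a closed oriented one-manifold in $B(q,C\de_1)$. The preimage $V$ of the ray is a properly embedded oriented surface in $B(q,98)$, with $\partial V=F$.

Triangulate the disc of radius $5$ in $\R^2$ at scale $\de_1$. Lift the vertices to $M$, and join adjacent ones by minimising geodesics. The lifted boundary is a loop $\ell$ in $B(q,6)\setminus B(q,4)$. It is a sum of loops in $B(q,6)$ of length at most $C\de_1$. Since $u\circ\ell$ winds once around $w$, we have $\ell\cdot V=\pm1$. There are two cases.

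Suppose first that $F$ has infinite order in $H_1(B(q,1))$. Then so does some loop at $q$ of length at most $C\de_1$. Set $z=q$ and $\rho=1$.

Otherwise, $mF=\partial S$ for some $m\geq1$ and some chain $S$ in $B(q,1)$. Then $mV-S$ is a locally finite cycle in $B(q,98)$ whose intersection with $\ell$ is $\pm m$. So one of the small loops making up $\ell$ has nonzero intersection with this cycle, and therefore has infinite order in $H_1(B(q,98))$. Let $z$ be its base point, and set $\rho=98$.

In either case, we have a loop of length at most $C\de_1$ and of infinite order in $\pi_1(B(q,\rho))$, based at a point $z$ with $d(q,z)\leq\rho/10$. Fix $\de_1$ so small that, after stretching lengths by $\de_1^{-1/2}$, Lemma \ref{unwrap} applies at $z$ with $N=B(q,\rho)$. This gives $\tV(q,\rho)\geq\de_1^{3/2}$, and \eqref{BG} completes the proof.
\end{proof}

\section{Ricci flow with noncollapsed covers -- proof of Lemma \ref{localflow}}

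We follow the iteration of \cite{Ho,ST2}. Volume enters it only through (Q6)(i), and we apply that estimate in a cover.

\begin{proof}[Proof of Lemma \ref{localflow}]
By scaling we may assume that $r=1$. Bishop--Gromov gives $v_0>0$ such that for $y\in\Omega$ and $\rho\leq1/3$, the $\rho$-ball about a lift of $y$ in the universal cover of $B(y,3\rho)$ has volume at least $v_0\rho^3$. Take $C_0$ and $\hat T$ from (Q6)(i), and set
$$c_0=2\Lambda C_0,\qquad \de_0=\frac1{100c_0},\qquad \tau=\min\Big\{1,\hat T,\hat S(c_0,\de_0),\frac1{\beta^2c_0}\Big\}.$$

Suppose that we have a flow on $\Omega_d\times[0,\ell]$, starting at $g_0$, with $|\Rm|\leq c_0/t$. Put $\rho=\sqrt{\ell/\tau}$, and assume that $2\rho^2\leq\de_0$. By (Q6)(ii) at scale $\rho$, we have $\Ric\geq-\rho^{-2}$ on $\Omega_{d+2\rho}\times[0,\ell]$.

Given $y\in\Omega_{d+5\rho}$, lift the flow to the universal cover of $B_{g_0}(y,3\rho)$. By (Q6)(iii), the time $t$ ball of radius $\rho$ about a lift of $y$ stays inside the time $0$ ball of radius $2\rho$. We may therefore apply (Q6)(i) upstairs, at scale $\rho$. This improves the curvature bound to $|\Rm|\leq C_0/t$ on $\Omega_{d+5\rho}$.

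Now apply (Q6)(iv) to $g(\ell)$ on this set, at scale $\sqrt{\ell/C_0}\leq\rho$. Using (Q6)(iii) once more, we see that the flow extends on $\Omega_{d+8\rho}$ until time $(1+a/C_0)\ell$. During the additional time we have $|\Rm|\leq\Lambda C_0/\ell\leq c_0/t$.

Since $\Omega$ is relatively compact, (Q6)(iv) allows us to start this process with $d=1/4$ and some uncontrolled $\ell>0$. The values of $\rho$ grow geometrically. So if $T=T(v)$ is small enough, we reach time $T$ with $d\leq1/2$, and with $2\rho^2\leq\de_0$ at every step. Finally, after reducing $T$, one application of (Q6)(ii) at scale $1/4$ gives $\Ric\geq-200c_0$ on $\Omega_1$.
\end{proof}

\section{The Seifert fibration}\label{seifert}

In this section and the next we assume that $k=2$. Pass to a subsequence such that $\tV(x_i,r)$ converges for all rational $r\in(0,1]$ and all $x$ in a countable dense set. By \eqref{BG}, for each $x\in X$ exactly one of the following then holds:
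\begin{itemize}
\item $\liminf_i\tV(x_i,r)>0$ for some $r\in(0,1]$, in which case we call $x$ \emph{fibred};
\item $\tV(x_i,r)\to0$ for every $r\in(0,1]$, in which case we call $x$ \emph{unfibred}.
\end{itemize}
We write $\Xo$ for the set of fibred points. Corollary \ref{identify} will show that this agrees with the notation of Theorem \ref{collapse}.

The set $\Xo$ is open, by \eqref{BG}. It contains every regular point, by Lemma \ref{planar} applied at a small fixed scale. Thus (Q2) tells us that $\Xo$ is dense, and that
\begin{equation}\label{ULC}
\text{two points of $\Xo$ at distance less than $\rho$ are joined in $\Xo$ by a path of length less than $\rho$.}
\end{equation}

\begin{prop}\label{fibration}
The set $\Xo$ is a connected surface without boundary. Each compact subset of $\Xo$ lies in the interior of a compact connected subsurface $K$ with the following property. After passing to a subsequence, there are compact submanifolds $K_i\subset M_i$ and Seifert fibrations $f_i:K_i\to K$, with $\sup_{y}d(y,f_i(y))\to0$, whose exceptional fibres lie over a fixed finite set.
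\end{prop}

\begin{proof}
By \eqref{ULC} it suffices to consider a compact connected set $C\subset\Xo$. By compactness and \eqref{BG}, there are $r,v>0$ such that $\tV(y,r)\geq v$ for all $y\in M_i$ within $5r$ of $C$, for large $i$. Lemma \ref{localflow} gives flows $g_i(t)$ on the $3r$-neighbourhoods of $C$, with constants independent of $i$.

Fix $T$ small compared with $r^2$. By (Q6)(iii), on the $2r$-neighbourhood of $C$ the distances of $g_i$ and $g_i(T)$ are uniformly bi-H\"older equivalent at small scales. Moreover, small $g_i(T)$-balls lie in small $g_i$-balls. By (Q6)(iv), we can modify $g_i(T)$ outside this neighbourhood to obtain complete manifolds $N_i$ of uniformly bounded curvature.

A subsequence of the $N_i$ converges to a pointed Alexandrov space $Z$. By the distance estimates, the identity maps converge to a homeomorphism from the open $r$-neighbourhood $O$ of $C$ onto an open subset of $Z$.

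The dimension of $Z$ is not three, because the lower Ricci bound limits the growth of volume under the flow, and the $M_i$ collapse. It is not less than two, because a length space that is locally homeomorphic to an interval has no tangent cone equal to $\R^2$. So (Q4) applies. It shows that $O$ is a surface, and it provides the fibrations, which we regard as maps to subsets of $O$.
\end{proof}

Since $\partial K_i$ converges to $\partial K$, the set $K_i$ contains all points of $M_i$ that are close to any given compact subset of the interior of $K$, for large $i$.

We fix an exhaustion of $\Xo$ by such subsurfaces $K^j$, and take a diagonal subsequence so that each $K^j$ carries fibrations. A statement about $f_i$ will be said to hold \emph{eventually} if it holds for the fibrations over $K^j$, for all large $j$ and for all $i$ that are large depending on $j$. We need no compatibility between different values of $j$. Curves in $\Xo$ are tacitly perturbed to miss the cone points.

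\begin{lemma}[The shadowing lemma]\label{shadow}
Given a compact set $C\subset X$ and $\de>0$, there is a finite graph $G\subset\Xo$, within $5\de$ of $C$, such that the following holds eventually. Every loop in $M_i$ within $\de$ of $C$ is freely homotopic, within $30\de$ of $C$, to a product of a loop in $f_i^{-1}(G)$ and conjugates of loops of diameter less than $20\de$.
\end{lemma}

\begin{proof}
Choose finitely many vertices in $\Xo$ that are $\de$-dense in the $2\de$-neighbourhood of $C$. Using \eqref{ULC}, join those at distance less than $5\de$ by paths in $\Xo$ of length less than $5\de$. Lift the vertices and edges to $M_i$. Now divide the given loop into arcs of diameter less than $\de$, and connect each division point to a lifted vertex at distance less than $2\de$.
\end{proof}

\section{The unfibred points}\label{unfibred}

Throughout this section, $x$ is an unfibred point. Our goal is to enclose $x_i$ in a ball of definite size. All radii are taken small compared with the diameter of $X$.

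\begin{lemma}[Small loops contract]\label{contract}
For each $R>0$ there exists $r>0$ such that for large $i$, every loop in $B(x_i,r)$ is null-homotopic in $B(x_i,R)$.
\end{lemma}

\begin{proof}
By Lemma \ref{spheres}, we may assume that $\pi_1(B(x_i,R))$ is torsion-free. If the lemma fails, then there are loops $\gamma_i$ at $x_i$, of length $l_i\to0$, that have infinite order in this group.

Fix a regular point $y\in B(x,R/10)$, and choose $n_i\to\infty$ with $n_il_i\to0$. In the universal cover of $B(x_i,R)$, the points $\gamma_i^j\tilde y_i$, for $0\leq j\leq n_i$, all lie in $B(\tilde x_i,R/5)$. By Bishop--Gromov, two of them are at distance $o(1)$. So there are loops at $y_i$ of length $o(1)$ and of infinite order.

Since $y$ is regular, Lemma \ref{unwrap} applies at $y_i$, at some small scale $s$ independent of $i$. It gives $\tV(x_i,R)\geq s^3$. This contradicts the assumption that $x$ is unfibred.
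\end{proof}

We now turn this into information about the surface $\Xo$.

\begin{lemma}[The disc lemma]\label{disc}
For each $R>0$ there exists $r>0$ such that every compact connected subset of $\Xo\cap B(x,r)$ lies in a closed disc in $\Xo\cap B(x,R)$. Moreover, $x$ is a limit of other unfibred points.
\end{lemma}

\begin{proof}
Given $\rho>0$, choose $r<\rho$ so that loops in $B(x_i,2r)$ contract in $B(x_i,\rho)$ for large $i$. Let $\ell$ be a closed curve in $\Xo\cap B(x,r)$. For each unfibred point $z$, choose $\rho_z>0$ so that for large $i$, loops in $B(z_i,2\rho_z)$ contract in $B(z_i,\tfrac12d(z,\ell))$. Set
$$E=\big(X\setminus\overline{B(x,2\rho)}\big)\cup\bigcup_z B(z,\rho_z).$$

\emph{Claim.} The curve $\ell$ has even intersection number with every closed curve in $\Xo$, and with every arc in $\Xo$ whose endpoints lie in $E$.

\smallskip
Let $\sigma$ be such a curve or arc, transverse to $\ell$. Eventually we can lift $\ell$ through $f_i$ to a loop $\ell_i$ in $B(x_i,2r)$. The surface $f_i^{-1}(\sigma)$ then has the same mod 2 intersection number with $\ell_i$ as $\sigma$ has with $\ell$. Each boundary fibre of this surface either lies outside $B(x_i,\rho)$, or bounds a singular disc that misses $\ell_i$. Adding these discs gives a mod 2 cycle relative to the complement of $B(x_i,\rho)$. Since $\ell_i$ contracts in that ball, the claim follows.

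\smallskip
Now let $L$ be a compact connected subsurface of $\Xo\cap B(x,r)$, and let $\ell$ be a boundary circle of $L$. By the claim, $\ell$ separates $\Xo$, and $E\cap\Xo$ lies on one side. The other side $D_\ell$ lies in $\overline{B(x,2\rho)}$ and stays away from the unfibred points. It is therefore a compact subsurface of $\Xo$.

If $\rho$ is small enough, the claim at a larger scale applies to all closed curves in $D_\ell$. So the mod 2 intersection form of $D_\ell$ vanishes, and $D_\ell$ is a disc. One of the discs $D_\ell$ must contain $L$. Otherwise their union with $L$ would be a closed surface, and hence all of $\Xo$, whereas $\Xo$ is not compact. This proves the first statement.

For the second, suppose that the distance sphere of some small radius $s$ about $x$ lies in $\Xo$. Let $L\subset\Xo\cap B(x,r)$ be a compact subsurface containing it in its interior. The frontier of $L\cup B(x,s)$ is a finite union of circles in $\Xo$. An arc in $\Xo$ from very near $x$ to outside $\overline{B(x,2\rho)}$ crosses this frontier an odd number of times. By the claim, it crosses each circle an even number of times, a contradiction.
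\end{proof}

\begin{cor}\label{identify}
A point of $X$ is fibred if and only if it has a neighbourhood homeomorphic to $\R^2$.
\end{cor}

\begin{proof}
One direction is Proposition \ref{fibration}. Suppose that the unfibred point $x$ has such a neighbourhood $\Delta$. By \eqref{ULC}, a small circle around $x$ can be approximated by a loop in $\Xo$ that still winds once around $x$. By Lemma \ref{disc}, this loop contracts in $\Xo\cap\Delta\subset\Delta\setminus\{x\}$, which is impossible.
\end{proof}

\begin{lemma}\label{nocone}
There exists $r>0$ such that for each compact set $C\subset\Xo\cap B(x,r)$, eventually $f_i$ has no exceptional fibre over $C$.
\end{lemma}

\begin{proof}
Choose $r$ so that $\pi_1(B(x_i,5r))$ is torsion-free for large $i$. Choose $\rho\in(0,r)$ so that loops in $B(x_i,2\rho)$ contract in $B(x_i,\tfrac12d(x,C))$. By \eqref{ULC}, there is a compact connected subsurface $L\subset\Xo\cap B(x,4r)$ whose interior contains $C$ and a point of $B(x,\rho)$.

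Suppose that there is a fibre of multiplicity $m\geq2$ over $C$, and let $V$ be a thin fibred solid torus around it. A regular fibre on $\partial V$ can be moved over a path in $L$ into $B(x_i,2\rho)$, and then contracted, all without entering $V$. By Dehn's lemma, it bounds an embedded disc in $B(x_i,5r)$ outside $V$. The union of $V$ with a neighbourhood of this disc is a punctured lens space with fundamental group $\Z_m$. This contradicts the choice of $r$.
\end{proof}

\begin{prop}[The ball proposition]\label{ball}
For each $R>0$ there exists $\sigma>0$ such that for large $i$, there is a closed three-ball $D_i$ with $B(x_i,\sigma)\subset D_i\subset B(x_i,R)$.
\end{prop}

\begin{proof}
Choose $r<R/5$ so that Lemma \ref{nocone} applies, and so that spheres in $B(x_i,5r)$ bound balls in $B(x_i,R)$. By Lemma \ref{disc}, choose $s<r/10$ so that compact connected subsets of $\Xo\cap B(x,2s)$ lie in discs in $\Xo\cap B(x,r)$, and fix an unfibred point $z\neq x$ in $B(x,s)$. Let $C$ be the distance sphere of radius $s$ about $x$, and put
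$$A_i=B(x_i,5r)\setminus\overline{B(x_i,\sigma)}.$$
We claim that there are $\de,\sigma>0$ such that for large $i$, every loop within $\de$ of $C$ contracts in $A_i$.

First let $\Delta$ be any closed disc in $\Xo\cap B(x,r)$. Eventually $f_i^{-1}(\Delta)$ is a solid torus whose fundamental group is generated by a regular fibre. This fibre can be moved over a fixed path in $\Xo\cap B(x,4r)$ to a point so close to $z$ that it contracts in $B(z_i,\tfrac12d(x,z))$. All of this takes place at a definite distance from $x$. So if $\sigma$ is small enough, depending on $\Delta$, then all loops in $f_i^{-1}(\Delta)$ eventually contract in $A_i$.

Each fibred point of $C$ is interior to such a disc. Each unfibred point $w\in C$ has a neighbourhood whose loops contract in $B(w_i,s/2)$. By compactness, there is $\de\in(0,s/100)$ such that, for small $\sigma$, all loops of diameter less than $20\de$ within $30\de$ of $C$ eventually contract in $A_i$.

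Now take the graph $G$ of Lemma \ref{shadow}. Each of its finitely many components lies in a disc $\Delta$ as above. After one further reduction of $\sigma$, the claim follows.

Let $\Sigma_i$ be a regular level set, at a height close to $s$, of a smooth approximation to $d(x_i,\cdot)$. Let $\tau_i$ be a minimising geodesic of length $2R$ from $x_i$. Then $\Sigma_i\cdot\tau_i=\pm1$, so some component of $\Sigma_i$ has nonzero intersection with $\tau_i$. By the claim, this component lifts to the universal cover of the component $A_i'$ of $A_i$ that contains it. Its homology class is therefore spherical.

Thus intersection with $\tau_i$ is a nonzero homomorphism $\pi_2(A_i')\to\Z$, and it is invariant under $\pi_1(A_i')$. The sphere theorem gives an embedded sphere in $A_i$ having nonzero intersection with $\tau_i$. This sphere bounds a ball $D_i\subset B(x_i,R)$, which must contain exactly one endpoint of $\tau_i$. That endpoint can only be $x_i$. Since $\partial D_i$ misses $B(x_i,\sigma)$, we are done.
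\end{proof}

\section{One-dimensional limits}\label{oned}

We now assume that $k=1$, so that $X$ is a one-manifold. Fix piecewise geodesic curves $\tau_i\subset M_i$ that follow $X$ once, passing in order through finer and finer nets. If $X$ is a circle, we take $\tau_i$ to be closed. A \emph{cross-section} at an interior point $s\in X$ is a sequence of closed connected oriented embedded surfaces $F_i\to s$ with $F_i\cdot\tau_i\neq0$.

Over an arc of $X$, every loop in $M_i$ is a sum of loops of diameter $o(1)$. So by Corollary \ref{dual}, a cross-section has zero intersection with all such loops, and it separates the left of $s$ from the right. In particular, cross-sections at the two ends of an arc bound a compact region converging to that arc.

\begin{lemma}\label{section}
At each interior point $s$ there is a cross-section consisting of spheres and tori.
\end{lemma}

\begin{proof}
Smooth a Gromov--Hausdorff approximation to $X$, and take a regular level set near $s$. This gives closed surfaces $\Sigma_i\to s$ with $\Sigma_i\cdot\tau_i=\pm1$. By (Q3), there are compact connected submanifolds $W_i\to s$, containing $\Sigma_i$, such that the fundamental group of each component of $\Sigma_i$ has virtually nilpotent image in $\pi_1(W_i)$.

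Such groups are amenable, so $[\Sigma_i]\in H_2(W_i)$ has zero Gromov norm \cite{Gr}. By (Q5), it is represented by embedded spheres and tori. One of these has nonzero intersection with $\tau_i$.
\end{proof}

Call an interior point $s$ \emph{toral} if, for some $\eta>0$ and all large $i$, no embedded sphere in $B(s_i,\eta)$ has nonzero intersection with $\tau_i$. Call $s$ \emph{spherical} if it has a cross-section consisting of spheres. As in Section \ref{seifert}, a diagonal subsequence over a countable dense set of points and radii ensures that every interior point is of one of these two types. The toral points form an open set.

\begin{lemma}\label{sphcontract}
Suppose that $s$ is spherical and that $R>0$ is small. Then there exists $r>0$ such that for large $i$, every loop in $B(s_i,r)$ contracts in $B(s_i,R)$.
\end{lemma}

\begin{proof}
A spherical cross-section $S_i$ cuts $U_i=B(s_i,R)$ into two sides $U_i^\pm$, and $\pi_1(U_i)=\pi_1(U_i^-)*\pi_1(U_i^+)$. Suppose that there are nontrivial loops converging to $s$. Cutting them along $S_i$, we obtain such loops on one side, say in $U_i^-$.

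The projection $\phi_i$ onto $\pi_1(U_i^-)$ then kills all loops in $U_i^+$, but does not kill some loop at $s_i$ of length $o(1)$. By Remark \ref{arms}, a geodesic heading into $U_i^+$ has two separated lifts. A lift of a geodesic heading into $U_i^-$ is separated from both. This contradicts Lemma \ref{branch}(a).
\end{proof}

\begin{prop}\label{product}
Either all interior points of $X$ are spherical, in which case we put $F=S^2$, or all are toral, in which case we put $F=T^2$. For large $i$, the region between cross-sections diffeomorphic to $F$ at two distinct points is diffeomorphic to $F\times I$.
\end{prop}

\begin{proof}
Suppose that $s$ is toral, with radius $\eta\leq1$. Cross-sections at nearby points, given by Lemma \ref{section}, are tori. They are incompressible in $B(s_i,\eta)$, since a compression would give a sphere in the same homology class. So if two of them lie at points within $\ep_0\eta/2$ of $s$, the fundamental group of the region between them injects into $\pi_1(B(s_i,\eta))$. This group is virtually nilpotent by (Q3), and the region is $T^2\times I$ by (Q5). By subdivision, the same holds over any compact arc of toral points.

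Next, suppose that a component of the toral set has an endpoint $s$ in the interior of $X$. Say the component lies to the left of $s$. Then $s$ is spherical. Choose $R$ so small that all points of $[s-3R,s)$ are toral, and take $r<R$ from Lemma \ref{sphcontract}. Choose tori $F_i''$ at $s-2R$ and $F_i'$ at $s-r/2$, a sphere $S_i$ at $s$, and any cross-section at $s+2R$.

Let $P_i\supset B(s_i,R)$ be the region between the outermost two surfaces, and let $N_i$ be the region between $F_i'$ and $S_i$. Since $\partial N_i$ is a torus and a sphere, Poincar\'e duality shows that $H_1(F_i';\Q)\to H_1(N_i;\Q)$ has rank one. Now $P_i$ is obtained from $N_i$ by adding a collar along $F_i'$ and gluing something along the sphere $S_i$. So $H_1(N_i;\Q)$ injects into $H_1(P_i;\Q)$. But every loop in $F_i'$ contracts in $P_i$, by the choice of $r$. This contradiction proves the first statement.

Finally, suppose that all interior points are spherical. The fundamental group of the region between two spheres near $s$ injects into $\pi_1(B(s_i,R))$. It is therefore trivial, by Lemma \ref{sphcontract}. The region is $S^2\times I$ by (Q5), and again we conclude by subdivision.
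\end{proof}

\begin{prop}\label{caps}
Let $x$ be an endpoint of $X$. A cross-section as in Proposition \ref{product}, at an interior point $s$, cuts off a compact region $C_i$ converging to $[x,s]$. If $F=T^2$, then $C_i$ is $S^1\times D^2$ or $K^2\tw I$ for large $i$. If $F=S^2$, then $C_i$ is $D^3$ or $\RP^2\tw I$.
\end{prop}

\begin{proof}
By Proposition \ref{product}, the caps for different values of $s$ differ by collars. Inclusions between them are therefore homotopy equivalences, and (Q3) shows that $\pi_1(C_i)$ is virtually nilpotent. This settles the case $F=T^2$.

If $F=S^2$, let $s$ tend to $x$ slowly with $i$, so that $C_i\to x$. The group $\pi_1(C_i)$ is a free factor of $\pi_1(M_i)$, and it is generated by the images of loops at $x_i$ of length $o(1)$. If it had at least three elements, then three of them would be words of length at most two in these generators. Remark \ref{arms} would then give three separated arms. So $\pi_1(C_i)$ has order at most two, and (Q5) applies.
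\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem fails for some $\lambda$. Take counterexamples $(M_i,g_i,x_i)$ for $\ep=1/i$, converging to $(X,x)$. It suffices to find, along a subsequence, pieces $N$ and $N'$ as in the theorem, with $\ep$ and $r$ independent of $i$.

If $k=0$, then the diameters tend to zero. By (Q3) and (Q5), we are in the first case of the theorem.

If $k=1$, choose $r$ small. At an interior point, take the regions between cross-sections at $x\pm r/2$ and at $x\pm2\lambda r$, and use Proposition \ref{product}. At an endpoint, take the caps cut off at distances $r/2$ and $2\lambda r$, and use Proposition \ref{caps}.

If $k=2$ and $x$ is fibred, take a fibration as in Proposition \ref{fibration}. Choose a small disc $\Delta'$ around $x$ that contains no cone point other than possibly $x$. Then choose $r$ with $B(x,2\lambda r)\subset\Delta'$, and a disc $\Delta\subset B(x,r/2)$ around $x$. The preimages of $\Delta$ and $\Delta'$ are solid tori that differ by a collar.

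If $k=2$ and $x$ is unfibred, apply Proposition \ref{ball} with $R=1$ to get $N'$ and $\sigma$. Apply it again with $R=r:=\sigma/2\lambda$ to get $N$. Nested three-balls differ by a collar.

If $k=3$, then the conclusion of Proposition \ref{ball} holds by \cite[Theorem 1.1]{ST2}. Indeed, the local flow constructed there has controlled curvature and injectivity radius at $x_i$ at a definite time, and by (Q6)(iii) its small geodesic balls are trapped between $g_i$-balls of controlled radii. We conclude as in the previous case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{collapse}]
Since the volume tends to zero, $k\leq2$. The case $k=0$ was treated above. The case $k=1$ follows from Propositions \ref{product} and \ref{caps}. When $X$ is a circle, we use finer and finer subdivisions to obtain a projection that moves points by $o(1)$.

Suppose then that $k=2$. By Corollary \ref{identify}, the two meanings of $\Xo$ agree. If $\Xo=X$, then Proposition \ref{fibration} with $K=X$ is all that we need. So assume that there are unfibred points.

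By Lemma \ref{disc} and the compactness of $X$, there is $\de>0$ such that every loop in $\Xo$ of diameter less than $20\de$ contracts in $\Xo$. By \eqref{ULC} and the subdivision used in Lemma \ref{shadow}, the group $\pi_1(\Xo)$ is generated by the loops in a finite graph. Hence $\Xo$ is the interior of a compact surface.

Choose a core $K$ so large that $\Xo\setminus K$, and also a slightly larger collar, lies in the union of finitely many of the balls of Lemma \ref{nocone}. Eventually there are no exceptional fibres over any given compact subset of that larger collar. Put $K_i=f_i^{-1}(K)$.

The set $\Xo\setminus K$ is a union of open annuli $E^1,\dots,E^m$. Their closures in $X$ are disjoint, by \eqref{ULC}. So the complement of the interior of $K_i$ has $m$ components $V_i^a$. Each is bounded by one torus, and $V_i^a$ converges to $\overline{E^a}$.

Fix one of them, $V=V_i^a$. Let $V'\supset V$ correspond to a slightly larger annulus $E'$, so that $V'$ is $V$ together with a collar. A fibre on $\partial V$ can be moved over a path in $E^a$ to a point near an unfibred point. There it contracts in $V$, by Lemma \ref{contract}. By Dehn's lemma,
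$$V=(S^1\times D^2)\,\#\,Q,$$
where $Q$ is closed and the meridian is a fibre. In the decomposition $\pi_1(V)=\Z*\pi_1(Q)$, the first factor is the image of $\pi_1(\partial V)$.

It remains to show that $Q$ is simply connected. All sufficiently small loops near $\overline{E^a}$ contract in $V'$. Near unfibred points this is Lemma \ref{contract}, and near fibred points they are multiples of a regular fibre. Apply Lemma \ref{shadow} with $C=\overline{E^a}$ and $\de$ small. It shows that every loop in $V$ is freely homotopic in $V'$ to a loop lying over a fixed compact annulus in $E'$. Hence it is freely homotopic to a loop in $\partial V'$.

So every element of $\Z*\pi_1(Q)$ is conjugate into $\Z$. This forces $\pi_1(Q)=1$, and $V$ is a solid torus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flowthm}]
Conditions (a) and (b) are equivalent by Corollary \ref{identify}. Condition (b) implies (c) by \eqref{BG} and Lemma \ref{localflow}. Finally, (c) implies (a), because the proof in Proposition \ref{fibration} that $O$ is a surface used nothing but the existence of flows satisfying \eqref{flowest}.
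\end{proof}

\begin{proof}[Proof of Corollary \ref{closedcor}]
Suppose that the corollary fails. Take counterexamples $M_i\to X$ for $\ep=T=1/i$ and $c_0=\alpha=i$. Since $X$ is a surface, $k$ is not $0$ or $1$. It is not $3$, because $X$ would then be a three-manifold \cite{ST2}. So $k=2$, and along a subsequence every point of $X$ is fibred.

Proposition \ref{fibration} gives the Seifert fibrations. By compactness and \eqref{BG}, there are $r,v>0$ such that $\tV(y,r)\geq v$ for all $y\in M_i$ and all large $i$. Lemma \ref{localflow}, with $\Omega=M_i$, then gives the flows with constants independent of $i$. This is a contradiction.
\end{proof}

\end{document}
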